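\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}_0}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The energy-critical fractional NLS without symmetry]{Global well-posedness and scattering for the energy-critical fractional nonlinear Schr\"odinger equation on $\R^2$ and $\R^3$ without symmetry}
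\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55}
\keywords{fractional nonlinear Schr\"odinger equation, energy-critical, scattering, non-radial data, ground state, entropy}

\begin{document}

\begin{abstract}
We prove global well-posedness and scattering for the defocusing energy-critical Schr\"odinger equation with dispersion $(-\Delta)^\alpha$, for all data in $\dot H^\alpha(\R^d)$, when $d=2$, $\frac12<\alpha<1$ and when $d=3$, $\frac34\le\alpha<1$. For the focusing equation we obtain the same conclusion below the ground state if, in addition, $\alpha\ge\frac d{d+1}$, and we show that it fails on $\R^2$ for $\alpha$ close to $\frac12$. Earlier large-data results required radial symmetry. The main tool is an \emph{entropy inequality} for almost divergence-free matrix fields, which takes the place of the interaction Morawetz estimate.
\end{abstract}

\maketitle

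\section{Introduction}

\subsection{Statement of the problem and main results}
We study the energy-critical fractional nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\begin{cases}
iu_t-(-\Delta)^\alpha u=\kappa|u|^pu,\qquad t\in\R,\quad x\in\R^d,\\
u(0,\cdot)=u_0\in\dot H^\alpha(\R^d),
\end{cases}
\qquad p:=\frac{4\alpha}{d-2\alpha}.
\end{equation}
It is defocusing for $\kappa=1$ and focusing for $\kappa=-1$. The scaling $u\mapsto\lambda^{\frac d2-\alpha}u(\lambda^{2\alpha}t,\lambda x)$ preserves both the equation and the conserved energy
\[
E(u):=\frac12\|u\|_{\dot H^\alpha}^2+\frac{\kappa}{p+2}\int_{\R^d}|u|^{p+2}\,dx .
\]
Our standing assumption is
\begin{equation}\label{range}
d=2,\quad \tfrac12<\alpha<1,\qquad\text{or}\qquad d=3,\quad\tfrac34\le\alpha<1 .
\end{equation}
Thus $p\ge2$, with equality only for $d=3$, $\alpha=\frac34$. A \emph{solution} on an interval $I$ is a function $u\in C(I;\dot H^\alpha)$ with $|u|^pu\in L^1_{\rm loc}(I;\dot H^\alpha)$ which satisfies Duhamel's formula.

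\begin{theorem}\label{thm:def}
Assume \eqref{range} and let $\kappa=1$. For every $u_0\in\dot H^\alpha(\R^d)$, problem \eqref{NLS} has a unique global solution, and
\begin{equation}\label{Zbound}
\|u\|_{L^{2p+2}_{t,x}(\R\times\R^d)}\le C(E(u_0)).
\end{equation}
Moreover, there are $u_\pm\in\dot H^\alpha$ such that $\|u(t)-e^{-it(-\Delta)^\alpha}u_\pm\|_{\dot H^\alpha}\to0$ as $t\to\pm\infty$.
\end{theorem}

The focusing equation has the stationary solution $W(x)=c_{d,\alpha}(1+|x|^2)^{\alpha-\frac d2}$, called the ground state.

\begin{theorem}\label{thm:foc}
Assume \eqref{range}, let $\kappa=-1$, and suppose that $\alpha\ge\frac d{d+1}$ (which is automatic for $d=3$). Then the conclusions of Theorem \ref{thm:def} hold for every $u_0\in\dot H^\alpha(\R^d)$ with
\begin{equation}\label{below}
E(u_0)<E(W),\qquad\|u_0\|_{\dot H^\alpha}<\|W\|_{\dot H^\alpha}.
\end{equation}
\end{theorem}

When the nonlinearity is a polynomial, it follows that high Sobolev norms stay bounded. This covers the cubic equation on $\R^3$ with $\alpha=\frac34$, and the powers $p=2k\ge4$ on $\R^2$ with $\alpha=\frac k{k+1}$.

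\begin{corollary}\label{cor:Hs}
In the setting of either theorem, let $p$ be an even integer and let $u_0\in H^s(\R^d)$, $s\ge\alpha$. Then
\[
\sup_{t\in\R}\|u(t)\|_{H^s}\le C(s,E(u_0))\,\|u_0\|_{H^s}.
\]
\end{corollary}

On $\R^2$, some additional lower bound on $\alpha$ is necessary in Theorem \ref{thm:foc}.

\begin{proposition}\label{prop:tw}
Let $d=2$ and $\kappa=-1$. If $\alpha>\frac12$ is close enough to $\frac12$, then \eqref{NLS} has a solution of the form $e^{i\omega t}U(x-ct)$, where $U\in H^\alpha\setminus\{0\}$ satisfies \eqref{below}. This solution does not scatter.
\end{proposition}

We do not know whether $\frac23$ is the optimal lower bound. Nor do we treat powers $p<2$, which occur for $d=3$, $\alpha<\frac34$ and for $d\ge4$; the estimates of Section \ref{sec:est} do not cover them.

\subsection{Motivation for the problem and known results}
The equation goes back to Laskin's fractional quantum mechanics \cite{Laskin}. Our starting point is the work of Kapetanios, Rodrigo and Sohinger \cite{KRS} on the defocusing cubic and Hartree equations on $\R^2$ and $\R^3$, in the energy-subcritical range $\alpha>\frac d4$. They bound $\|u(t)\|_{H^s}$ by a power of $t$. On $\R^3$ the exponent is $\frac s{4\alpha-3}+\epsilon$, which diverges as $\alpha\downarrow\frac34$. At $\alpha=\frac34$ the cubic equation is energy-critical, and conservation of energy by itself does not even give global existence. Theorem \ref{thm:def} and Corollary \ref{cor:Hs} settle this endpoint, with exponent zero.

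For $\alpha=1$, the defocusing energy-critical problem on $\R^3$ was solved by Bourgain \cite{Bourgain} for radial data, and by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} in general. Kenig and Merle \cite{KM} treated radial focusing solutions below the ground state. Their symmetry assumption was removed by Killip and Visan \cite{KV} for $d\ge5$, by Dodson \cite{Dodson} for $d=4$, and recently by Su and Zhao \cite{SZ} for $d=3$. These non-radial proofs use Galilean invariance or interaction Morawetz estimates. Both tools rest on the fact that the mass current is a multiple of the momentum density, which is false for $\alpha<1$.

In the fractional case, Hong and Sire \cite{HS} proved local well-posedness and small-data scattering at the critical regularity for $d\ge2$ and $p>2$. Guo, Sire, Wang and Zhao \cite{GSWZ} proved global well-posedness and scattering for \eqref{NLS} with \emph{radial} data, assuming \eqref{below} in the focusing case, for $\frac d{2d-1}<\alpha<1$ and $2\alpha<d<6\alpha$. This is the result closest to ours. Theorems \ref{thm:def} and \ref{thm:foc} remove its symmetry assumption in the whole two-dimensional range, and for $\alpha\ge\frac34$ in three dimensions. For a subcritical radial result, see \cite{SWYZ}. We know of no earlier large-data scattering theorem for \eqref{NLS} with $\alpha<1$ and without symmetry.

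Small traveling waves for the half-wave equation, $\alpha=\frac12$, were constructed in \cite{KLR,BGLV}. Proposition \ref{prop:tw} is in the same spirit.

\subsection{Methodology}
By induction on energy \cite{Bourgain,KM}, a failure of \eqref{Zbound} produces a solution consisting of a single bubble. On consecutive time intervals of length $r_k^{2\alpha}$, the bubble has width $r_k$ and center $x_k$. We make no attempt to control the centers, or to prove that this solution has finite mass or momentum.

Instead, we integrate the stress tensor over a long time interval $[0,R^{2\alpha}]$. By local conservation of momentum, the resulting matrix field on $\R^d$ is almost divergence-free at all scales between the width of the bubble and $R$. It is essentially carried by balls whose radii satisfy $\sum r_k^{2\alpha}=R^{2\alpha}$, so it behaves like a measure of dimension at most $2\alpha<2$. However, a divergence-free matrix-valued measure of rank at least two has dimension at least two \cite{AR,ADHR}. Lemma \ref{lem:entropy} is a quantitative form of this principle which tolerates errors in $L^1$. In the focusing case the rank condition comes from a dilation in $d-1$ of the variables.

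Several earlier ideas are related to this argument. Serre \cite{Serre} used the integrability of divergence-free positive tensors to obtain a priori estimates in fluid dynamics. Martingales and the heat flow were applied to the dimension of constrained measures in \cite{ASW,Stolyarov}, and entropy averaged over scales is a standard tool in fractal geometry \cite{HoSh}. Pausader \cite{Pausader} used a virial identity transverse to the momentum as a substitute for Galilean invariance. An anisotropic dilation is also combined with the sharp Sobolev inequality in \cite{SZ}.

\subsection{Organization of the paper}
Section \ref{sec:not} fixes notation, and Section \ref{sec:est} contains the linear and nonlinear estimates. The two theorems and the corollary are proved in Section \ref{sec:proof}. Section \ref{sec:app} gives the proofs of the entropy inequality, of the local theory, and of Proposition \ref{prop:tw}.

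\section{Terminology and auxiliary results}\label{sec:not}
All constants may depend on $d$ and $\alpha$. We set
\[
H:=(-\Delta)^\alpha,\qquad S(t):=e^{-itH},\qquad F(z):=\kappa|z|^pz,\qquad\nu:=\tfrac d2-\alpha,
\]
so that $p\nu=2\alpha$, $\frac p{p+2}=\frac{2\alpha}d$ and $\frac12=\frac1{p+2}+\frac\alpha d$. The Fourier transform is unitary, $\langle f,g\rangle:=\int f\bar g$, and $A:B:=\sum A_{ij}B_{ij}$ for matrices. The space $\cH:=\dot H^\alpha(\R^d)$ embeds in $L^{p+2}$, and compactly in $L^r_{\rm loc}$ for $r<p+2$. Its subspace $\cS:=\{f:\widehat f\in C_c^\infty(\R^d\setminus\{0\})\}$ is dense.

Fix a radial $\varphi\in C_c^\infty(B(0,2))$ with $0\le\varphi\le1$ and $\varphi=1$ on $B(0,1)$. Let $P_{\le N}$ be the multiplier with symbol $\varphi(\xi/N)$, and put $P_{>N}:=1-P_{\le N}$ and $u_N:=P_Nu:=(P_{\le N}-P_{\le N/2})u$. Sums and suprema over frequencies run over $2^{\mathbb Z}$.

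Define
\[
Df(x):=\Big(\int\frac{|f(x)-f(y)|^2}{|x-y|^{d+2\alpha}}\,dy\Big)^{1/2}.
\]
Then $\|Df\|_2=c\|f\|_\cH$, and Minkowski's inequality gives $\|Df\|_r\lesssim\|f\|_{W^{1,r}}$ for $r\ge2$. From the identity $(gf)(x)-(gf)(y)=g(y)(f(x)-f(y))+f(x)(g(x)-g(y))$ we obtain
\begin{equation}\label{product}
\|gf\|_\cH\lesssim\big(\|g\|_\infty+\|Dg\|_{d/\alpha}\big)\|f\|_\cH,\qquad
\|gDf\|_2\lesssim\|gf\|_\cH+\|fDg\|_2 .
\end{equation}

\begin{lemma}\label{lem:flux}
Let $\varphi_{\rho,y}:=\varphi((\cdot-y)/\rho)$. As $\rho\to\infty$, we have $\im\langle Hf,\varphi_{\rho,y}f\rangle\to0$, uniformly for $y\in\R^d$ and for $f$ in a compact subset of $\cH$.
\end{lemma}

\begin{proof}
The quantity $\|g\|_\infty+\|Dg\|_{d/\alpha}$ is invariant under translations and dilations. By \eqref{product}, these quadratic forms are therefore uniformly bounded on $\cH$, and it suffices to consider one $f\in\cS$. Since $\langle Hf,f\rangle$ is real, we may replace $\varphi_{\rho,y}$ by $\varphi_{\rho,y}-\varphi_{\rho,y}(0)=O(|x|/\rho)$, and the claim follows.
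\end{proof}

To treat both signs together, let $\cG:=\cH$ and $E_*:=\infty$ if $\kappa=1$. If $\kappa=-1$, let $\cG$ be the set defined by \eqref{below} and let $E_*:=E(W)=\frac\alpha d\|W\|_\cH^2$. The sharp Sobolev inequality \cite{Lieb} reads $\|f\|_{p+2}^{p+2}\le\|W\|_\cH^{-p}\|f\|_\cH^{p+2}$. Hence
\begin{equation}\label{trap}
E(f)\ge\tfrac\alpha d\|f\|_\cH^2\qquad\text{if }\kappa=1\text{ or }\|f\|_\cH\le\|W\|_\cH .
\end{equation}
For $E_1<E_*$, the set $\{f\in\cG:E(f)\le E_1\}$ is therefore closed and bounded in $\cH$. Also, a continuous curve of constant energy which meets $\cG$ stays in $\cG$.

\section{Estimates in \texorpdfstring{$Y^s$}{Y} spaces}\label{sec:est}

\subsection{Strichartz estimates}
For an interval $I\ni t_0$, let $Y(I)$ be the space of functions
\[
u(t)=S(t-t_0)f-i\int_{t_0}^tS(t-\tau)g(\tau)\,d\tau,\qquad f\in\cH,\quad g\in L^1(I;\cH).
\]
For such $u$ and for $s\ge\alpha$, put
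\[
\|u\|_{Y^s}:=\|u\|_{L^\infty_t\dot H^s}+\|g\|_{L^1_t\dot H^s},\qquad
[u]_N:=\|f_N\|_2+\|g_N\|_{L^1_tL^2_x},\qquad\|u\|_Z:=\|u\|_{L^{2p+2}_{t,x}}.
\]
Then $Y(I)$ is a Banach space with norm $\|\cdot\|_Y:=\|\cdot\|_{Y^\alpha}$, and $\sum_NN^{2s}[u]_N^2\lesssim\|u\|_{Y^s}^2$. No constant in this section depends on $I$.

We use three known estimates:
\begin{align}
\|S(t)f\|_{W^{1,r}}&\lesssim_f(1+|t|)^{-d(\frac12-\frac1r)},&&f\in\cS,\ 2\le r\le\infty,\label{disp}\\
\|u_N\|_{L^q_tL^r_x}&\lesssim N^{\frac d2-\frac dr-\frac{2\alpha}q}[u]_N,&&q,r\ge2,\ \tfrac2q+\tfrac dr\le\tfrac d2,\ (q,r,d)\ne(2,\infty,2),\label{str}\\
\|u_Nv_M\|_{L^2_{t,x}}&\lesssim M^{\frac{d-1}2}N^{\frac12-\alpha}[u]_N[v]_M,&&M\le N.\label{bil}
\end{align}
For free solutions, \eqref{disp} and \eqref{str} follow from \cite{COX} (see also \cite[Section 2]{HS}) and Bernstein's inequality, while \eqref{bil} follows from \cite[Proposition 3.4]{KRS} and scaling. Minkowski's inequality extends \eqref{str} and \eqref{bil} to $Y(I)$.

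\begin{lemma}\label{lem:interp}
Let $\beta(u):=\sup_NN^{-\nu}\|u_N\|_{L^\infty_{t,x}}$. Then
\begin{equation}\label{inverse}
\|u\|_Z^{2p+2}\lesssim\beta(u)^{2p-2}\|u\|_Y^4\lesssim\|u\|_Y^{2p+2}.
\end{equation}
If $p>2$, there is $\theta\in(0,1)$ such that $\|u\|_{L^p_tL^\infty_x}\lesssim\|u\|_Z^\theta\|u\|_Y^{1-\theta}$.
\end{lemma}

\begin{proof}
For $b_1,b_2>0$ we have $\sum_N\min(N^{b_1}A_1,N^{-b_2}A_2)\lesssim A_1^\theta A_2^{1-\theta}$, where $\theta=b_2/(b_1+b_2)$.

First take $b_1=\nu$, $b_2=\alpha-\frac\nu2=\frac{\nu(p-1)}2$ and $h:=\sup_NN^{b_2}|u_N|$. Then $|u|^{2p+2}\lesssim\beta(u)^{2p-2}h^4$ pointwise. By \eqref{str}, $\|h\|_{L^4_{t,x}}+\beta(u)\lesssim\|u\|_Y$, which gives \eqref{inverse}.

Next fix $q\in(2,p)$, and take $b_1=\frac d{2p+2}=2\alpha(\frac1p-\frac1{2p+2})$, $b_2=2\alpha(\frac1q-\frac1p)$ and $h(t):=\sup_NN^{b_2}\|u_N(t)\|_\infty$. Bernstein's inequality gives $\|u(t)\|_\infty\lesssim\|u(t)\|_{2p+2}^\theta h(t)^{1-\theta}$, and \eqref{str} gives $\|h\|_{L^q_t}\lesssim\|u\|_Y$. Since $\frac1p=\frac\theta{2p+2}+\frac{1-\theta}q$, H\"older's inequality finishes the proof.
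\end{proof}

\subsection{Nonlinear estimates}
For $p>2$ we rely on the $L^p_tL^\infty_x$ norm, as in \cite{HS}. For $p=2$ we use \eqref{bil} instead.

\begin{proposition}\label{prop:nl}
There is $\theta\in(0,1)$ such that
\begin{equation}\label{nl}
\|F(u)-F(v)\|_{L^1_t\cH}\lesssim(\|u\|_Z+\|v\|_Z)^\theta(\|u\|_Y+\|v\|_Y)^{p-\theta}\|u-v\|_Y .
\end{equation}
If $p$ is an even integer and $s\ge\alpha$, then also
\begin{equation}\label{nls}
\|F(u)\|_{L^1_t\dot H^s}\lesssim_s\|u\|_Z^\theta\|u\|_Y^{p-\theta}\|u\|_{Y^s}.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Case 1: $p>2$.} Fix a time and let $b:=\|u\|_\infty+\|v\|_\infty$. Since $|F''(z)|\lesssim|z|^{p-1}$, the mean value theorem for $(z_1,z_2)\mapsto F(z_1+z_2)-F(z_1)$ gives
\[
D(F(u)-F(v))\lesssim b^pD(u-v)+b^{p-1}\|u-v\|_\infty Dv .
\]
We take the $L^1_tL^2_x$ norm and apply Lemma \ref{lem:interp} to obtain \eqref{nl}. For even $p$, the Kato--Ponce inequality gives $\|F(u)\|_{\dot H^s}\lesssim\|u\|_\infty^p\|u\|_{\dot H^s}$, and hence \eqref{nls}.

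\textbf{Case 2: $p=2$, $d=3$, $\alpha=\frac34$.} Complex conjugates do not affect the estimates and are omitted. After ordering the frequencies, a product of three functions becomes a sum of terms
\[
\Lambda_{ij}(u,v,w):=\sum_Nu_N\,v_{2^{-i}N}\,w_{2^{-j}N},\qquad0\le i\le j,
\]
and of their permutations, each occurring at most once. The $N$th summand has Fourier support in $\{|\xi|\lesssim N\}$. Since $s>0$, it follows that
\[
\|\Lambda_{ij}\|_{L^1_t\dot H^s}\lesssim\big\|\sup_M\|v_M\|_\infty\big\|_{L^2_t}\,B_j\lesssim\|v\|_YB_j,\qquad
B_j^2:=\sum_NN^{2s}\|u_Nw_{2^{-j}N}\|_{L^2_{t,x}}^2,
\]
where we used \eqref{str} with $(q,r)=(2,\infty)$. By \eqref{bil},
\begin{equation}\label{B1}
B_j\lesssim2^{-j/4}\|u\|_{Y^s}\|w\|_Y .
\end{equation}
By \eqref{str} and H\"older's inequality, $\|u_N\|_{L^4_{t,x}}\lesssim N^{3/8}[u]_N$ and
\[
\|w_M\|_{L^4_{t,x}}\le\|w_M\|_{L^6_{t,x}}^{3/8}\|w_M\|_{L^{10/3}_{t,x}}^{5/8}\lesssim M^{-3/8}\|w\|_Z^{3/8}\|w\|_Y^{5/8}.
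\]
Thus $B_j\lesssim2^{3j/8}\|u\|_{Y^s}\|w\|_Z^{3/8}\|w\|_Y^{5/8}$. When $s=\alpha$, exchanging the two $L^4$ estimates gives the same bound with $u$ and $w$ exchanged. We take the geometric mean with \eqref{B1}, giving \eqref{B1} the weight $\frac34$. With $\theta=\frac3{32}$, this yields
\begin{equation}\label{tri}
\|\Lambda_{ij}(u,v,w)\|_{L^1_t\dot H^s}\lesssim2^{-\theta j}\|u\|_{Y^s}\|v\|_Y\|w\|_Z^\theta\|w\|_Y^{1-\theta},
\end{equation}
and for $s=\alpha$ we may exchange $u$ and $w$ on the right. Summing over $i\le j$ proves \eqref{nls}. Each product in $F(u)-F(v)$ contains $u-v$ once, so the first or the third slot of $\Lambda_{ij}$ holds $u$ or $v$. Placing the $Z$ norm on that slot proves \eqref{nl}.
\end{proof}

\begin{lemma}\label{lem:dec}
Let $v\in Y(\R)$, and let $(w_n)$ be bounded in $Y(\R)$ with $w_n(t)\wto0$ in $\cH$ for every $t$. Then
\[
\Psi(v,w_n):=F(v+w_n)-F(v)-F(w_n)\to0\qquad\text{in }L^1(\R;\cH).
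\]
\end{lemma}

\begin{proof}
By \eqref{nl} and density in $Y(\R)$, we may assume that $v$ is a finite sum of terms $\zeta(t)S(t)f$ with $f\in\cS$ and $\zeta$ bounded. We first show that, for each fixed $N$,
\begin{equation}\label{weak}
\|g\tilde w_n\|_{L^p_tL^2_x}\to0\qquad\text{for }g\in\{v,\,Dv,\,v_M\},\quad\tilde w_n\in\{w_n,\,P_{\le N}w_n,\,P_Nw_n\}.
\end{equation}
For fixed $t$, the functions $|\tilde w_n(t)|^2$ are bounded in $L^{(p+2)/2}$ and tend to zero in $L^1_{\rm loc}$. Hence they tend to zero weakly, and $\|g(t)\tilde w_n(t)\|_2\to0$. By \eqref{disp}, this norm is $\lesssim\|g(t)\|_{d/\alpha}\lesssim(1+|t|)^{-\nu}$. As $p\nu=2\alpha>1$, dominated convergence gives \eqref{weak}.

\textbf{Case 1: $p>2$.} Let $b_n:=\|v\|_\infty+\|w_n\|_\infty$, which is bounded in $L^p_t$. We have $|\partial_{z_1}\Psi(z_1,z_2)|\lesssim(|z_1|+|z_2|)^{p-1}|z_2|$, and symmetrically in $z_2$. Changing one variable at a time in the definition of $D$, and then using \eqref{product}, we get
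\[
\|\Psi(v,w_n)\|_\cH\lesssim b_n^{p-1}\big(\|w_nDv\|_2+\|vDw_n\|_2\big)\lesssim b_n^{p-1}\big(\|w_nDv\|_2+\|vw_n\|_\cH\big).
\]
By \eqref{weak}, it remains to show that $vw_n\to0$ in $L^p_t\cH$. For large $N$, the function $vP_{>N}w_n$ is $O(N^{\frac12-\alpha})$ in $L^2_t\cH$ by \eqref{bil}, and $O(1)$ in $L^\infty_t\cH$ by \eqref{product}. It is therefore small in $L^p_t\cH$, uniformly in $n$. For fixed large $N$, we have $\|vP_{\le N}w_n\|_{L^p_t\cH}\lesssim N^\alpha\|vP_{\le N}w_n\|_{L^p_tL^2_x}\to0$.

\textbf{Case 2: $p=2$.} Now $\Psi(v,w_n)$ is a sum of products $vw_nz_n$ with $z_n\in\{v,w_n\}$. By \eqref{tri}, the terms $\Lambda_{ij}$ with $j\ge j_0$ contribute $o(1)$ as $j_0\to\infty$, uniformly in $n$. Since $v$ has finitely many nonzero dyadic pieces, only finitely many frequency triples remain. For each of them, \eqref{weak} and \eqref{str} give
\[
\|v_M\,P_Nw_n\,P_Kz_n\|_{L^1_t\cH}\lesssim_{M,N,K}\|v_MP_Nw_n\|_{L^2_{t,x}}\|P_Kz_n\|_{L^2_tL^\infty_x}\to0 .\qedhere
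\]
\end{proof}

\section{Proof of Theorems \ref{thm:def} and \ref{thm:foc}}\label{sec:proof}

\subsection{Local-in-time bounds}
The following consequences of Proposition \ref{prop:nl} are proved in Section \ref{sec:app}.

\begin{proposition}\label{prop:local}
Let $B>0$, and let $I$ be an interval containing $t_0$.
\begin{enumerate}
\item[(i)] Suppose that $\|v\|_{Y(I)}\le B$ and that
\[
\epsilon:=\|u_0-v(t_0)\|_\cH+\|(i\partial_t-H)v-F(v)\|_{L^1(I;\cH)}\le\epsilon_0(B).
\]
Then there is a solution $u$ on $I$ with $u(t_0)=u_0$ and $\|u-v\|_{Y(I)}\le C(B)\epsilon$.
\item[(ii)] Each $u_0\in\cH$ generates a unique maximal solution, defined on an open interval. If $u_0$ is small, the solution is global and $\|u\|_{Y(\R)}\lesssim\|u_0\|_\cH$.
\item[(iii)] If a solution satisfies $\|u\|_{L^\infty(I;\cH)}+\|u\|_{Z(I)}\le B$, then $\|u\|_{Y(I)}\le C(B)$. Hence $u$ extends past any finite endpoint of $I$ and scatters at any infinite one. For even $p$ and $s\ge\alpha$, we also have $\|u\|_{L^\infty(I;\dot H^s)}\le C(B,s)\|u(t_0)\|_{\dot H^s}$.
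\item[(iv)] Solutions conserve the energy, and $\frac d{dt}\int\varphi_{\rho,y}|u|^2\,dx=2\im\langle Hu,\varphi_{\rho,y}u\rangle$.
\end{enumerate}
\end{proposition}

For $0\le E_1<E_*$, let $\Sigma(E_1)$ be the supremum of $\|u\|_{Z(I)}$ over all solutions $u:I\to\cG$ of energy at most $E_1$. By Proposition \ref{prop:local} and \eqref{trap}, both theorems amount to the finiteness of $\Sigma$ on $[0,E_*)$.

\subsection{A minimal solution}

\begin{proposition}\label{prop:min}
Suppose that $\Sigma(E_1)=\infty$ for some $E_1<E_*$. Then there exist a solution $u$, times $0=t_0<t_1<\cdots$, points $x_k\in\R^d$, a compact set $\cK\subset\cG\setminus\{0\}$ and a constant $C_0$ with the following property. If $J_k:=[t_k,t_{k+1}]$ and $r_k:=|J_k|^{1/(2\alpha)}$, then for all $k\ge0$,
\begin{equation}\label{ap}
r_{k+1}\le C_0r_k,\qquad\text{and}\qquad r_k^\nu\,u(t,x_k+r_k\,\cdot)\in\cK\quad\text{for }t\in J_k .
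\end{equation}
\end{proposition}

\begin{proof}
Let $E_c:=\inf\{E_1:\Sigma(E_1)=\infty\}$. By the small-data theory, $0<E_c<E_*$. We only consider solutions in $\cG$ whose energy is below a fixed number in $(E_c,E_*)$.

Call $J$ a \emph{unit interval} for $u$ if $\|u\|_{Z(J)}=1$. By Proposition \ref{prop:local}(iii) and \eqref{inverse}, there are then $\tau\in J$, $y\in\R^d$ and $N$ such that the solution $\tilde u(t,x):=N^{-\nu}u(\tau+N^{-2\alpha}t,\,y+N^{-1}x)$ satisfies
\begin{equation}\label{bubble}
|P_1\tilde u(0,0)|\ge c_0
\end{equation}
for a fixed $c_0>0$. We call $\tilde u$ the renormalization of $u$ at $J$.

\textbf{Step 1: compactness.} Let $u_n$ be maximal solutions which satisfy \eqref{bubble} and $\limsup E(u_n)\le E_c$, and whose $Z$ norms on $\{t\ge0\}$ and on $\{t\le0\}$ both tend to infinity. We claim that $u_n(0)$ converges in $\cH$ along a subsequence.

By \eqref{bubble}, we may assume that $u_n(0)\to\phi\ne0$ weakly and almost everywhere. Let $\psi_n:=u_n(0)-\phi$. Weak convergence and the Brezis--Lieb lemma \cite{BL} give
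\[
\|u_n(0)\|_\cH^2=\|\phi\|_\cH^2+\|\psi_n\|_\cH^2+o(1),\qquad E(u_n)=E(\phi)+E(\psi_n)+o(1).
\]
Suppose that $\liminf\|\psi_n\|_\cH>0$. By the first identity, \eqref{trap} applies to $\phi$, and to $\psi_n$ for large $n$. By the second, these functions then lie in $\cG$ and have energy at most $E_c-c$, for some $c>0$. They generate global solutions $v$ and $w_n$, which are bounded in $Y(\R)$.

The functions $F(w_n)$ are bounded in $L^\infty_tL^{(p+2)/(p+1)}_x$. Hence $\langle S(-t)w_n(t),f\rangle$ is equicontinuous in $t$ for each $f\in\cS$, and along a subsequence $w_n(t)\wto w(t)$ for every $t$. By local compactness, $F(w_n(t))\wto F(w(t))$ in $L^{(p+2)/(p+1)}$. Fatou's lemma gives $F(w)\in L^1_t\cH$, and Duhamel's formula tested against $\cS$ passes to the limit. So $w$ is a solution with $w(0)=0$, and $w=0$ by uniqueness.

By Lemma \ref{lem:dec}, Proposition \ref{prop:local}(i) now applies to $v+w_n$. It shows that $u_n$ is bounded in $Y(\R)$ for large $n$, a contradiction. Therefore $u_n(0)\to\phi$ along a subsequence.

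Let $v$ be the maximal solution with data $\phi$. By Proposition \ref{prop:local}(i) and (iii), $v$ has infinite $Z$ norm in both time directions, and $u_n\to v$ in $Y(I)$ for every compact interval $I$ in its lifespan.

\textbf{Step 2: construction of $u$.} For large $n$, choose a solution of energy at most $E_c+\frac1n$ which has $2n+1$ consecutive unit intervals, and renormalize it at the middle one. Step 1 produces a solution $u\ne0$ in $\cG$, with $E(u)\le E_c$ and with infinite $Z$ norm in both directions.

Divide its forward lifespan into consecutive unit intervals $J_k$. Let $u_k$ be the renormalization of $u$ at $J_k$, with parameters $(\tau_k,x_k,N_k)$. Step 1 applies to $u_k$ along any sequence $k\to\infty$; let $v$ be the limit along a subsequence. Choose a compact interval $I\ni0$ such that $v$ has $Z$ norm larger than $2$ on both $I\cap\{t\ge0\}$ and $I\cap\{t\le0\}$.

For large $k$ in the subsequence, the rescaled copies of $J_k$ and $J_{k+1}$ lie in $I$. On each of them $v$ has $Z$ norm at least $\frac12$, so their lengths are also bounded below. Thus $N_kr_k\sim N_kr_{k+1}\sim1$, and the values of $u_k$ on the rescaled copy of $J_k$ approach the compact set $v(I)$. Since every sequence has such a subsequence, $r_{k+1}/r_k$ is bounded and the functions in \eqref{ap} form a precompact set. Its closure $\cK$ lies in $\{f\in\cG:E(f)=E(u)\}$, which does not contain $0$.
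\end{proof}

From now until the end of Subsection \ref{sub:end}, $u$ denotes this solution, and constants may depend on it.

\subsection{The stress matrix}
For $f\in\cH$, define the real symmetric matrix
\[
\cT(f):=2\alpha\int|\xi|^{2\alpha-2}\,\xi\otimes\xi\,|\widehat f(\xi)|^2\,d\xi+\frac{\kappa p}{p+2}\|f\|_{p+2}^{p+2}\,\mathrm{Id}.
\]
It is Lipschitz on bounded subsets of $\cH$ and invariant under $f\mapsto r^\nu f(y+r\,\cdot)$. Let
\[
\Gamma:=\{B=B^{\mathsf T}:\ \tr B>e\cdot Be\text{ for all unit vectors }e\}.
\]
This set is convex. It contains no matrix $\lambda\,e\otimes e$, so all of its elements have rank at least two.

\begin{lemma}\label{lem:rank}
If $\kappa=1$, or if $\kappa=-1$ and $\alpha\ge\frac d{d+1}$, then $\cT(f)\in\Gamma$ for every $f\in\cG\setminus\{0\}$.
\end{lemma}

\begin{proof}
For $\kappa=1$ the matrix is positive definite. Let $\kappa=-1$. After a rotation we may take $e=e_1$. Write $x=(x_1,x')$ and $f^\lambda(x):=\lambda^{\frac{d-1}4}f(x_1,\sqrt\lambda\,x')$. Then
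\[
h(\lambda):=E(f^\lambda)=\frac12\int(\xi_1^2+\lambda|\xi'|^2)^\alpha|\widehat f|^2\,d\xi-\frac{\lambda^{(d-1)p/4}}{p+2}\|f\|_{p+2}^{p+2},
\qquad4h'(1)=\tr\cT(f)-\cT_{11}(f).
\]
The assumption on $\alpha$ is equivalent to $(d-1)p/4\ge1$, so $h$ is concave. Since $\|f^\lambda\|_\cH\to\infty$ as $\lambda\to\infty$, there is $\lambda_*>1$ with $\|f^{\lambda_*}\|_\cH=\|W\|_\cH$. By \eqref{trap}, $h(\lambda_*)\ge E(W)>h(1)$. Concavity gives $h'(1)>0$.
\end{proof}

\subsection{A virial identity at a single scale}
For $\rho>0$, let $\cF_\rho$ be the set of smooth real vector fields with $\|\nabla^jX\|_\infty\le\rho^{1-j}$ for $j=0,1,2$. These fields need not decay or be monotone. Let $P:=P_{>1/\rho}$, and let $\cA_X:=X\cdot\nabla+\frac12\dv X$, which is skew-symmetric. For $f\in H^\infty:=\bigcap_mH^m$, define
\[
M_{X,\rho}(f):=\langle-iP\cA_XPf,f\rangle,\qquad Q_{X,\rho}(f):=2\re\langle P\cA_XPf,\,Hf+F(f)\rangle .
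\]
If $\tilde f=r^\nu f(y+r\,\cdot)$ and $\tilde X=r^{-1}X(y+r\,\cdot)$, then $\tilde X\in\cF_{\rho/r}$ and
\begin{equation}\label{scale}
M_{X,\rho}(f)=r^{2\alpha}M_{\tilde X,\rho/r}(\tilde f),\qquad Q_{X,\rho}(f)=Q_{\tilde X,\rho/r}(\tilde f).
\end{equation}

\begin{lemma}\label{lem:virial}
Both functionals extend continuously to $\cH$, and the following hold uniformly in $\rho>0$ and $X\in\cF_\rho$.
\begin{enumerate}
\item[(i)] $|M_{X,\rho}(f)|\lesssim\rho^{2\alpha}\|f\|_\cH^2$, and $Q_{X,\rho}$ is Lipschitz on bounded subsets of $\cH$.
\item[(ii)] $\frac d{dt}M_{X,\rho}(u(t))=Q_{X,\rho}(u(t))$.
\item[(iii)] There is a bounded nonincreasing function $\omega$, with $\omega(\lambda)\to0$ as $\lambda\to\infty$, such that
\[
|Q_{X,\rho}(u(t))-\nabla X(x_k):\cT(u(t))|\le\omega(\rho/r_k)\qquad\text{for all }k\text{ and }t\in J_k .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{scale} we may take $\rho=1$. Put $g:=Pf$, so that $\|g\|_{H^\alpha}\lesssim\|f\|_\cH$. The operator $\cA_X$ maps $H^1$ to $L^2$. By duality and interpolation it maps $H^{1/2}$ to $H^{-1/2}$. As $\alpha>\frac12$, this bounds $M_{X,1}$.

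The quadratic part of $Q_{X,1}(f)$ is $\re\langle(\dv X)g,Hg\rangle+2\re\langle X\cdot\nabla g,Hg\rangle$. The first term is $O(\|g\|_{H^\alpha}^2)$, because $\dv X\in W^{1,\infty}$. The second is a constant multiple of
\begin{multline*}
\iint\frac{(X(x)\cdot\nabla_x+X(y)\cdot\nabla_y)|g(x)-g(y)|^2}{|x-y|^{d+2\alpha}}\,dx\,dy\\
=\iint\frac{|g(x)-g(y)|^2}{|x-y|^{d+2\alpha}}\Big[(d+2\alpha)\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}-\dv X(x)-\dv X(y)\Big]dx\,dy .
\end{multline*}
Here the boundary term on $\{|x-y|=\epsilon\}$ is $O(\epsilon^{2-2\alpha})$ and vanishes in the limit. The bracket is bounded, so the quadratic part is a bounded form on $\cH$.

For the nonlinear part, write $P\cA_XP=\cA_X-\mathcal R$, where $\mathcal R:=P_{\le1}\cA_X+P\cA_XP_{\le1}$. The operator $\mathcal R$ is bounded on $L^{p+2}$: in its first term we write $\cA_Xf=\dv(Xf)-\frac12(\dv X)f$, so that in both terms the derivative falls on $P_{\le1}$. Integration by parts gives
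\begin{equation}\label{pot}
2\re\langle\cA_Xf,F(f)\rangle=\frac{\kappa p}{p+2}\int\dv X\,|f|^{p+2}\,dx .
\end{equation}
Both \eqref{pot} and $\langle\mathcal Rf,F(f)\rangle$ are Lipschitz on bounded subsets of $L^{p+2}$. This proves (i).

(ii) We work on a compact interval and set $u^\epsilon:=P_{\le1/\epsilon}P_{>\epsilon}u$. This function is absolutely continuous in time with values in every $H^m$. By dominated convergence and \eqref{nl},
\begin{equation}\label{reg}
u^\epsilon\to u\ \text{ in }Y,\qquad e^\epsilon:=(i\partial_t-H)u^\epsilon-F(u^\epsilon)\to0\ \text{ in }L^1_t\cH .
\end{equation}
Since $-iP\cA_XP$ is symmetric, $\frac d{dt}M_{X,\rho}(u^\epsilon)=Q_{X,\rho}(u^\epsilon)+O(\rho^{2\alpha}\|u^\epsilon\|_\cH\|e^\epsilon\|_\cH)$. We integrate in time and let $\epsilon\to0$.

(iii) By \eqref{ap} and \eqref{scale}, it suffices to show that
\[
\sup_{f\in\cK}\ \sup_{X\in\cF_\rho}|Q_{X,\rho}(f)-\nabla X(0):\cT(f)|
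\]
is bounded and tends to zero as $\rho\to\infty$. Boundedness follows from (i). By (i) and the compactness of $\cK$, we need to check the convergence only for a single $f\in\cS$.

Write $X=X_0+X_1$, where $X_0(x):=X(0)+Bx$ and $B:=\nabla X(0)$. The Fourier support of $\cA_{X_0}f$ is contained in that of $f$. For large $\rho$ we thus have $Pf=f$ and $P\cA_{X_0}Pf=\cA_{X_0}f$. The constant $X(0)$ contributes nothing, and
\[
2\re\langle\cA_{X_0}f,Hf\rangle=\frac d{d\tau}\Big|_{\tau=0}\big\|e^{\frac\tau2\tr B}f(e^{\tau B}\cdot)\big\|_\cH^2=\frac d{d\tau}\Big|_{\tau=0}\int|e^{\tau B^{\mathsf T}}\xi|^{2\alpha}|\widehat f|^2\,d\xi .
\]
Together with \eqref{pot}, this shows that the contribution of $X_0$ is exactly $B:\cT(f)$. Finally, $|X_1|\lesssim|x|^2/\rho$ and $|\nabla X_1|\lesssim|x|/\rho$. Hence $\|P\cA_{X_1}f\|_2\lesssim_f\rho^{-1}$, and the contribution of $X_1$ is $O_f(\rho^{-1})$.
\end{proof}

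\subsection{The entropy inequality}
Let $G_\rho(x):=(2\pi\rho^2)^{-d/2}e^{-|x|^2/(2\rho^2)}$. The next lemma does not involve the equation; its proof is in Section \ref{sec:app}.

\begin{lemma}[Entropy inequality]\label{lem:entropy}
Let $0<a<2$, and let $\cC$ be a compact convex set of real symmetric $d\times d$ matrices, all of rank at least two. Given finitely many $x_k\in\R^d$, $r_k>0$ and $\cT_k\in\cC$, define
\begin{equation}\label{Arho}
R^a:=\sum_kr_k^a,\qquad A_\rho(x):=\sum_{k:\,r_k\le\rho}r_k^a\,\cT_k\,G_\rho(x-x_k).
\end{equation}
Then
\[
\cL:=\sum_kr_k^a\log\frac R{r_k}\le C(a,d,\cC)\,(R^a+\cD),\qquad\text{where}\quad\cD:=\int_0^R\|\dv A_\rho\|_{L^1}\,d\rho .
\]
\end{lemma}

It implies that a single interval $J_k$ occupies a fixed fraction of $[0,t_n]$. In the radial theory of Bourgain \cite{Bourgain}, a statement of this kind comes from the localized Morawetz estimate.

\begin{proposition}\label{prop:long}
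There is $c>0$ such that $\max_{k<n}|J_k|\ge c\,t_n$ for all $n\ge1$.
\end{proposition}

\begin{proof}
Let $\cC$ be the convex hull of $\cT(\cK)$. It is compact, and it lies in $\Gamma$ by Lemma \ref{lem:rank}. We apply Lemma \ref{lem:entropy} with $a=2\alpha$, with the indices $0\le k<n$, and with
\[
\cT_k:=\frac1{|J_k|}\int_{J_k}\cT(u(t))\,dt\in\cC .
\]
Note that $R^a=t_n$. If $V$ is a vector field with $|V|\le1$, then a fixed multiple of $\rho\,G_\rho*V$ belongs to $\cF_\rho$. By duality,
\[
\rho\,\|\dv A_\rho\|_1\lesssim\sup_{X\in\cF_\rho}\Big|\sum_{k<n,\ r_k\le\rho}\int_{J_k}\nabla X(x_k):\cT(u(t))\,dt\Big| .
\]
We replace the integrand by $Q_{X,\rho}(u(t))$, using Lemma \ref{lem:virial}(iii). The indices in the sum split into maximal blocks of consecutive integers. By Lemma \ref{lem:virial}(i) and (ii), the integral of $Q_{X,\rho}(u)$ over each block is $O(\rho^a)$. Every block, except possibly the last, ends at an index $k$ with $r_k\le\rho<r_{k+1}\le C_0r_k$. Therefore
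\[
\rho\,\|\dv A_\rho\|_1\lesssim\rho^a+\rho^a\,\#\{k<n:r_k\le\rho<C_0r_k\}+\sum_{k<n,\ r_k\le\rho}r_k^a\,\omega(\rho/r_k).
\]
We integrate over $(0,R)$ against $d\rho/\rho$. The first two terms contribute $O(R^a)$. For the third, note that $\int_1^\Lambda\omega(\lambda)\frac{d\lambda}\lambda\le\epsilon\log\Lambda+C_\epsilon$ for all $\epsilon>0$ and $\Lambda\ge1$. Thus
\[
\cD\lesssim\epsilon\cL+(1+C_\epsilon)R^a,
\]
uniformly in $n$. For small $\epsilon$, Lemma \ref{lem:entropy} now gives $\cL\lesssim R^a$. Since $\cL\ge R^a\log(R/\max_{k<n}r_k)$, the claim follows.
\end{proof}

\subsection{Proof of the theorems}\label{sub:end}
Suppose that one of the theorems fails, and let $u$ be given by Proposition \ref{prop:min}. There are sequences of indices $i=i(n)$ and $j=j(n)$ such that
\begin{equation}\label{collapse}
|t_i-t_j|\lesssim r_i^{2\alpha},\qquad r_j/r_i\to0 .
\end{equation}
Indeed, if $(t_n)$ is bounded, then $r_n\to0$, and we take $i=0$ and $j=n$. If $t_n\to\infty$, we take $j=0$ and let $i<n$ maximize $|J_i|$; then \eqref{collapse} follows from Proposition \ref{prop:long}.

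We show that \eqref{collapse} contradicts local conservation of mass. For large $L$, let
\[
m_n(t):=r_i^{-2\alpha}\int\varphi_{Lr_i,x_i}\,|u(t)|^2\,dx=\int\varphi(x/L)\,|r_i^\nu u(t,x_i+r_ix)|^2\,dx .
\]
Since $\cK$ is compact and $0\notin\cK$, there is $c_1>0$ with $m_n(t_i)\ge c_1$ for all $n$ and all large $L$.

By \eqref{collapse}, every interval $J_k$ between $t_i$ and $t_j$ has $r_k\lesssim r_i$. By Proposition \ref{prop:local}(iv), \eqref{ap}, scaling and Lemma \ref{lem:flux}, the quantity $r_i^{2\alpha}|m_n'(t)|$ tends to zero as $L\to\infty$, uniformly in $n$ and in $t$ between $t_i$ and $t_j$. We can therefore fix $L$ so that $m_n(t_j)\ge c_1/2$ for all $n$.

On the other hand, $r_i^\nu u(t_j,x_i+r_i\,\cdot)$ is a translate of an element of $\cK$ rescaled to width $r_j/r_i\to0$. It tends to zero weakly in $\cH$, hence strongly in $L^2_{\rm loc}$. So $m_n(t_j)\to0$. This contradiction proves Theorems \ref{thm:def} and \ref{thm:foc}. \qed

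\subsection{Proof of Corollary \ref{cor:Hs}}
The bound in $\dot H^s$ follows from \eqref{Zbound}, \eqref{trap} and Proposition \ref{prop:local}(iii). For the $L^2$ norm, we integrate the identity in Proposition \ref{prop:local}(iv) from $0$ to $t$ and let $\rho\to\infty$. Lemma \ref{lem:flux} and Fatou's lemma give $\|u(t)\|_2\le\|u_0\|_2$. \qed

\section{Appendix}\label{sec:app}

\subsection{Proof of Lemma \ref{lem:entropy}}
For $\min_kr_k\le\rho\le R$, define
\[
\mu:=\sum_{r_k\le\rho}r_k^a\,G_\rho(x-x_k),\qquad\Theta:=\frac{A_\rho}\mu\in\cC,\qquad v:=\rho\nabla\log\mu,\qquad d\sigma:=\mu\,dx\,\frac{d\rho}\rho .
\]
The total mass of $\sigma$ is $\cL$. Away from the radii $r_k$, both $\mu$ and $A_\rho$ solve the heat equation $\rho\partial_\rho f=\rho^2\Delta f$. For fixed $\rho$, the functions $\Theta$, $v$ and their derivatives grow at most polynomially in $x$. This justifies the integrations by parts below.

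The vector $v(x)$ is the average of $(x_k-x)/\rho$ with weights $r_k^aG_\rho(x-x_k)/\mu(x)$, so Jensen's inequality applies to it. Moreover, $\log\mu+|x|^2/(2\rho^2)$ is convex, being the logarithm of a sum of exponentials of affine functions. Hence
\begin{equation}\label{v}
\int\big(|v|^2+|v|^3\big)\,d\sigma\lesssim\cL,\qquad\rho\nabla v\ge-\mathrm{Id}.
\end{equation}
We estimate $\int|v|^2\,d\sigma$ from below and from above.

\textbf{Step 1: lower bound.} Let $\mathcal E(\rho):=\int\mu\log(\rho^{d-a}\mu)\,dx$, and set $\mathcal E=0$ for $\rho<\min_kr_k$. Away from the radii $r_k$,
\[
\rho\,\mathcal E'(\rho)=\int\big(d-a-|v|^2\big)\mu\,dx .
\]
The function $y\log y$ is superadditive. Adding the $k$th term at $\rho=r_k$ therefore changes $\mathcal E$ by at least
\[
r_k^a\int G_{r_k}\log(r_k^dG_{r_k})\,dx=-\tfrac d2\log(2\pi e)\,r_k^a .
\]
At $\rho=R$ we have $R^{d-a}\mu\le1$, so $\mathcal E(R)\le0$. It follows that
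\begin{equation}\label{lower}
(d-a)\cL\le\int|v|^2\,d\sigma+CR^a .
\end{equation}

\textbf{Step 2: oscillation of $\Theta$.} Let $\mathcal V(\rho):=\int|A_\rho|^2\mu^{-1}dx\ge0$, with the Hilbert--Schmidt norm, and set $\mathcal V=0$ for $\rho<\min_kr_k$. Away from the radii $r_k$,
\[
\rho\,\mathcal V'(\rho)=\rho^2\int\big(2\Theta:\Delta(\Theta\mu)-|\Theta|^2\Delta\mu\big)\,dx=-2\int|\rho\nabla\Theta|^2\mu\,dx .
\]
The function $(A,\mu)\mapsto|A|^2/\mu$ is convex and homogeneous of degree one, hence subadditive. Adding the $k$th term therefore increases $\mathcal V$ by at most $|\cT_k|^2r_k^a$. Consequently,
\begin{equation}\label{osc}
\int|\rho\nabla\Theta|^2\,d\sigma\lesssim R^a .
\end{equation}

\textbf{Step 3: use of the divergence.} We have $\rho\dv A_\rho=(\Theta v+\rho\dv\Theta)\mu$. By \eqref{osc} and the Cauchy--Schwarz inequality, $\int|\Theta v|\,d\sigma\lesssim\cD+(R^a\cL)^{1/2}$. Interpolating with the third moment in \eqref{v} gives
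\begin{equation}\label{Thetav}
\int|\Theta v|^2\,d\sigma\lesssim\cL^{1/2}\big(\cD+(R^a\cL)^{1/2}\big)^{1/2}.
\end{equation}

\textbf{Step 4: upper bound.} Fix $b\in(a,2)$. By compactness, every matrix in $\cC$ has two eigenvalues of modulus at least some fixed $c>0$. We can thus fix $\epsilon>0$, depending only on $b$ and $\cC$, such that $\Pi:=\epsilon^2(\epsilon^2+\Theta^2)^{-1}$ satisfies $\tr\Pi\le d-b$. This matrix also satisfies
\[
\Pi\ge0,\qquad\mathrm{Id}-\Pi\le\epsilon^{-2}\Theta^2,\qquad|\nabla\Pi|\lesssim|\nabla\Theta| .
\]
Since $v\mu=\rho\nabla\mu$, integration by parts and \eqref{v} give
\[
\int(v\cdot\Pi v)\,\mu\,dx=-\int\big(\Pi:\rho\nabla v+\rho\dv\Pi\cdot v\big)\mu\,dx\le\int\big(d-b+C|\rho\nabla\Theta||v|\big)\mu\,dx .
\]
We integrate against $d\rho/\rho$ and use \eqref{v} and \eqref{osc}, which yields
\[
\int|v|^2\,d\sigma\le(d-b)\cL+C(R^a\cL)^{1/2}+\epsilon^{-2}\int|\Theta v|^2\,d\sigma .
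\]
Combining this with \eqref{lower} and \eqref{Thetav}, we obtain
\[
(b-a)\cL\lesssim R^a+(R^a\cL)^{1/2}+(\cD\cL)^{1/2}+R^{a/4}\cL^{3/4}.
\]
Young's inequality gives $\cL\lesssim R^a+\cD$. \qed

\subsection{Proof of Proposition \ref{prop:local}}
(i) Let $\eta=\eta(B)>0$ be small. By \eqref{inverse}, we can divide $I$, starting from $t_0$, into $O_B(1)$ intervals $J$ with $\|v\|_{Z(J)}\le\eta$. On the ball $\{\|u-v\|_{Y(J)}\le\eta\}$ we have $\|u\|_{Z(J)}\lesssim\eta$. By \eqref{nl}, the Duhamel map has Lipschitz constant at most $\frac12$ there. On an interval adjacent to $t_0$ it moves $v$ by at most $2\epsilon$, so it has a fixed point within $4\epsilon$ of $v$. Iterating over the intervals proves (i).

(ii) Apply (i) to $v=S(t)u_0$. By \eqref{nl}, the norm of $F(v)$ in $L^1_t\cH$ is $O(\|u_0\|_\cH^{p+1})$ on $\R$, and is therefore small on short intervals. Uniqueness follows from \eqref{nl} on intervals where both solutions have small $Z$ norm.

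(iii) If $\|u\|_{Z([\tau,t])}\le\eta$, then \eqref{nl} shows that $y(t):=\|u\|_{Y([\tau,t])}$ satisfies $y\le B+C\eta^\theta y^{p+1-\theta}$. For small $\eta=\eta(B)$, continuity gives $y\le2B$. Summing over $O_B(1)$ intervals bounds $\|u\|_{Y(I)}$. In particular $F(u)\in L^1(I;\cH)$, so $S(-t)u(t)$ converges at the endpoints of $I$. This gives continuation and scattering.

Now let $p$ be even, and let $\eta=\eta(B,s)$ be small. Divide $I$ into $O_{B,s}(1)$ intervals $J$ on which $\|u\|_Z+2\|F(u)\|_{L^1_t\cH}\le\eta$, and let $\tau$ be the endpoint of $J$ closer to $t_0$. The Picard iterates $u^{(m)}$ starting from $S(t-\tau)u(\tau)$ stay in the ball from (i), now centered at $u$, and converge to $u$. By \eqref{nls},
\[
\|u^{(m+1)}\|_{Y^s(J)}\le\|u(\tau)\|_{\dot H^s}+\tfrac12\|u^{(m)}\|_{Y^s(J)} .
\]
Hence $\|u\|_{L^\infty(J;\dot H^s)}\le2\|u(\tau)\|_{\dot H^s}$, and we iterate.

(iv) The regularization \eqref{reg} is valid for any solution. The functionals $E$ and $\int\varphi_{\rho,y}|f|^2$ are $C^1$ on $\cH$, with derivatives bounded on bounded sets. Direct differentiation gives the two identities for $u^\epsilon$, with errors $O(\|e^\epsilon\|_\cH)$. We integrate in time and let $\epsilon\to0$, using \eqref{product}. \qed

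\subsection{Proof of Proposition \ref{prop:tw}}
Write $2\alpha=1+\epsilon$, so that $p\to2$ as $\epsilon\to0$. Let $L$ be the Fourier multiplier with symbol
\[
q(\xi):=|\xi|^{1+\epsilon}-(1+\epsilon)\xi_1+2\epsilon .
\]
If $LU=|U|^pU$, then $u:=e^{2i\epsilon t}U(x-(1+\epsilon)te_1)$ satisfies \eqref{NLS} in the sense of distributions.

By convexity of $|\xi|^{1+\epsilon}$, we have $q\ge\epsilon$. For $|\xi|\ge e^2$, we have $q\ge(1-(1+\epsilon)e^{-2\epsilon})|\xi|^{1+\epsilon}$. Hence
\begin{equation}\label{q}
q(\xi)\gtrsim\epsilon\,(1+|\xi|)^{2\alpha},
\end{equation}
uniformly for small $\epsilon$. Define
\[
m:=\inf_{f\in H^\alpha\setminus\{0\}}\frac{\langle Lf,f\rangle}{\|f\|_{p+2}^2}>0,\qquad
m_*:=\inf_{f\in\cH\setminus\{0\}}\frac{\|f\|_\cH^2}{\|f\|_{p+2}^2}=\|W\|_\cH^{\frac{2p}{p+2}} .
\]
By the explicit formula in \cite{Lieb}, $m_*$ is bounded below as $\epsilon\to0$. On the set $\{|\xi_1-1|\le\frac12,\ |\xi_2|\le\sqrt\epsilon\}$ we have $q\lesssim\epsilon$. Testing with $f(x_1,\sqrt\epsilon\,x_2)$, for a fixed Schwartz function $f$ with Fourier support in $[\frac12,\frac32]\times[-1,1]$, gives $m\lesssim\epsilon^{\frac12+\frac1{p+2}}$. In particular, $m<m_*$ for small $\epsilon$.

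\textbf{Existence.} We use the argument of Brezis and Nirenberg \cite{BN}. Let $f_n$ be a minimizing sequence with $\|f_n\|_{p+2}=1$; it is bounded in $H^\alpha$. Suppose that $\|P_{\le N}f_n\|_\infty\to0$ for every $N$. Then $\|P_{>N}f_n\|_{p+2}\to1$ for every $N$. Since $q(\xi)/|\xi|^{2\alpha}\to1$ at infinity, this forces $m\ge m_*$, which is false.

After translations and passage to a subsequence, $f_n$ therefore converges weakly and almost everywhere to some $f\ne0$. With $\ell:=\|f\|_{p+2}^{p+2}$, the Brezis--Lieb lemma gives $1\ge\ell^{\frac2{p+2}}+(1-\ell)^{\frac2{p+2}}$. Hence $\ell=1$, and $f$ is a minimizer.

The function $U:=m^{1/p}f$ solves $LU=|U|^pU$. By \eqref{q},
\[
\|U\|_\cH^2\lesssim\epsilon^{-1}\langle LU,U\rangle=\epsilon^{-1}m^{\frac{p+2}p}\lesssim\epsilon^{\frac2p-\frac12}\to0 .
\]
Since $E(U)\le\frac12\|U\|_\cH^2$, condition \eqref{below} holds for small $\epsilon$.

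\textbf{Regularity.} Fix such an $\epsilon$. By \eqref{q} and Mikhlin's theorem, $L^{-1}$ maps $L^r$ to $W^{2\alpha,r}$ for $1<r<\infty$. For large $\lambda$, the function $V:=|U|^p1_{\{|U|>\lambda\}}$ is small in $L^{1/\alpha}$. By the H\"older and Sobolev inequalities, $L^{-1}V$ is then a contraction on both $L^{p+2}$ and $L^{p+2}\cap L^{2p+2}$. Now
\[
(1-L^{-1}V)U=L^{-1}\big(|U|^pU\,1_{\{|U|\le\lambda\}}\big)\in L^{p+2}\cap L^{2p+2},
\]
so $U\in L^{2p+2}$. Thus $F(U)\in L^2$, which gives $U\in H^{2\alpha}\subset L^\infty$ and then $F(U)\in\cH$. So $u$ is a solution in the sense of Section 1. Its $L^{p+2}$ norm is constant in time, whereas that of a free solution tends to zero by \eqref{disp} and density. Hence $u$ does not scatter. \qed

\end{document}
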